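\documentclass[11pt]{article}
\usepackage{a4}
\usepackage{amsthm, amsmath, amssymb, cite, enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Pivot-minor-closed classes are polynomially $\chi$-bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that in every proper pivot-minor-closed class of graphs, the chromatic number is at most a polynomial in the clique number. We also confirm Davies' conjecture that proper vertex-minor-closed classes are linearly 2-controlled.
\end{abstract}

\section{Introduction}

A hereditary class of graphs is \emph{$\chi$-bounded} if its members satisfy $\chi(G)\le f(\omega(G))$ for some function $f$, and \emph{polynomially $\chi$-bounded} if $f$ can be taken to be a polynomial. Davies~\cite{davies} proved Geelen's conjecture that forbidding a vertex-minor gives a $\chi$-bounded class (definitions are in Section~2). The bound given by that proof is far from polynomial. We obtain a polynomial bound, and we need only forbid a pivot-minor.

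\begin{theorem}\label{main}
For every proper pivot-minor-closed class $\mathcal G$ there is an integer $d$ such that $\chi(G)\le\omega(G)^d$ for all $G\in\mathcal G$.
\end{theorem}

Choi, Kwon and Oum~\cite{cko} conjectured that these classes are $\chi$-bounded, and proved this when a cycle is forbidden. Davies~\cite{davies} proved their conjecture for 2-controlled classes and has since announced the general case (see~\cite{survey}). We know of no written proof, and we do not assume the result. Davies~\cite{eh} also showed that these classes have the strong Erd\H{o}s--Hajnal property. Hickingbotham, Illingworth, Micek and Walczak~\cite{himw} recently gave another proof of $\chi$-boundedness for vertex-minors.

Polynomial bounds were proved for circle graphs by Davies and McCarty~\cite{circle}, and for graphs of bounded rank-width by Bonamy and Pilipczuk~\cite{bp}. Kim, Kwon, Oum and Sivaraman~\cite{kkos} asked for such a bound in every proper vertex-minor-closed class. This is a special case of Theorem~\ref{main}. The theorem also covers classes, such as the pivot-minors of line graphs~\cite{oum}, that contain every graph as a vertex-minor. The exponent has to depend on the class, already for bounded rank-width~\cite{bp}. We make no attempt to estimate it.

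Let $\chi^{(r)}(G)$ be the largest chromatic number of a ball of radius $r$ in $G$. A class is \emph{linearly $r$-controlled} if its members satisfy $\chi(G)\le c\chi^{(r)}(G)$ for some constant $c$. Davies~\cite{davies} proved this for proper vertex-minor-closed classes with $r=9$, and conjectured it with $r=2$. Our method settles this too.

\begin{theorem}\label{control}
For every proper vertex-minor-closed class $\mathcal G$ there is a constant $c$ such that $\chi(G)\le c\chi^{(2)}(G)$ for all $G\in\mathcal G$.
\end{theorem}

The radius cannot be lowered to 1, because of circle graphs (see~\cite{davies}).

\section{Preliminaries}

We write $\chi(X)$ and $\omega(X)$ for the parameters of the subgraph induced on $X$. A vertex or set is \emph{pure} to a set disjoint from it if it is complete or anti-complete to that set. A vertex \emph{distinguishes} two others if it is adjacent to exactly one of them. A set distinguishes an edge if one of its vertices distinguishes the two ends.

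\emph{Local complementation} at $v$ complements the subgraph induced on $N(v)$, and \emph{pivoting} an edge $hz$ is local complementation at $h$, $z$ and $h$ in turn. \emph{Vertex-minors} are obtained by local complementations and vertex deletions, and \emph{pivot-minors} by pivots and vertex deletions. A class is \emph{proper} if it omits some graph.

All matrices are over $\mathbb F_2$. We regard a symmetric matrix $A$ both as a bilinear form and as a graph, with a \emph{loop} for each non-zero diagonal entry. A set $Y$ is \emph{nonsingular} if $A[Y]$ is. Then each vector $u$ has a unique \emph{lift} $\hat u\in u+\operatorname{span}(Y)$ orthogonal to $Y$. To \emph{eliminate} $Y$ is to pass to the Schur complement, which is given on the remaining vertices by $(A/Y)(u,v)=A(\hat u,v)$. We use the following standard facts freely.
\begin{itemize}
\item Elimination can be done in stages, and is unaffected by a change of basis in $\operatorname{span}(Y)$. The changes made by eliminating anti-complete sets add.
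\item Eliminating a looped vertex complements its neighbourhood, loops included.
\item Eliminating an edge $hz$ with unlooped ends toggles the pairs of vertices whose neighbourhoods in $\{h,z\}$ are non-empty and different. This is the same as pivoting $hz$ and deleting its ends. So if $G$ has no loops, then $G/Y$ has no loops and is a pivot-minor of $G$.
\item Suppose that $G$ has no loops and every vertex of $Y$ is pure to $X$. Then eliminating $Y$ preserves $G[X]$, and keeps or complements the neighbourhood in $X$ of each other vertex. Indeed $x+x'$ is its own lift for $x,x'\in X$.
\end{itemize}

A \emph{perturbation of rank $\rho$} adds a symmetric matrix of rank at most $\rho$. Its diagonal is added too, so it may create loops.

\begin{lemma}\label{perturb}
Let $A$ and $E$ be symmetric matrices on the disjoint union $Y\cup Z$, with $\operatorname{rank}E\le\rho$ and $(A+E)[Y]$ nonsingular. Then for some $Y'\subseteq Y$, the matrices $(A+E)/Y$ and $(A/Y')[Z]$ differ by rank at most $2\rho$.
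\end{lemma}

\begin{proof}
Choose $Y'$ with $A[Y']$ nonsingular and $|Y'|=\operatorname{rank}A[Y]\ge|Y|-\rho$. For $x$ supported on $Z$, let $\hat x$ be its lift for $A+E$ and $Y$. The vectors $x$ such that $E\hat x=0$ and $\hat x$ vanishes on $Y-Y'$ form a subspace of codimension at most $2\rho$. For these, $\hat x$ is also the lift for $A$ and $Y'$, so the two matrices send $x$ to the same vector.
\end{proof}

We shall reach our final contradiction by counting.

\begin{lemma}\label{count}
For every proper hereditary class $\mathcal G$ and every $\rho$ there is a graph $F$ with the following property. Let $\Gamma$ be obtained from $F$ by adding loops, and let $\Gamma[J]$ be nonsingular with $|J|=\operatorname{rank}\Gamma$. Then $\Gamma[J]^{-1}$ is not within rank $\rho$ of any graph of $\mathcal G$ with loops added.
\end{lemma}

\begin{proof}
Let $H\notin\mathcal G$. Since $K_r$ contains $\Omega(r^2)$ edge-disjoint cliques of size $|V(H)|$, there is $\eta>0$ such that $\mathcal G$ has at most $2^{(1-\eta)r^2/2+O(r)}$ graphs on a given $r$-set. The matrix $\Gamma$ is determined by $J$ and its rows indexed by $J$. So the number of graphs on $[k]$ without the property is at most
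\[\sum_{r\le k}2^{(1-\eta)r^2/2+r(k-r)+O(k)}=\sum_{r\le k}2^{(k^2-\eta r^2-(k-r)^2)/2+O(k)},\]
which is less than $2^{\binom k2}$ for large $k$.
\end{proof}

Besides Ramsey's theorem and the perfection of comparability graphs, we need two known results.

\begin{theorem}[Davies and McCarty~\cite{circle}]\label{circle}
Every circle graph $G$ has $\chi(G)\le7\omega(G)^2$.
\end{theorem}

\begin{theorem}[Bondy~\cite{bondy}]\label{bondy}
Every strongly connected orientation of a complete multipartite graph with at least three parts has a cyclic triangle.
\end{theorem}

Here is the plan. In Sections~3 and~4 we find, in a counterexample, a set of very large chromatic number with many covers, each of which distinguishes all its edges. The covers may interact as they do in circle graphs, and Section~5 rules this out. Otherwise Section~7 uses them to join small subgraphs to a set of nodes in any way we please. Such networks might still produce only line graphs. Section~6 supplies a small subgraph that prevents this, and in Section~8 we produce arbitrary graphs on the nodes. Section~9 proves Theorem~\ref{control}.

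\section{Separated sets}

This section gives a substitute for levelling that works even when neighbourhoods have large chromatic number. We use a variant of the delayed decomposition of Bourneuf and Thomass\'e~\cite{bt}. We sort vertices by the scale of a clique number, as Chudnovsky, Penev, Scott and Trotignon~\cite{cpst} do for substitution.

A set $X$ is \emph{separated} if for each edge of $G[X]$ there are vertices $u,a\notin X$ such that $u$ distinguishes its ends, and $a$ is either complete to $X$ and non-adjacent to $u$, or anti-complete to $X$ and adjacent to $u$.

\begin{lemma}\label{separated}
Let $d\ge1$. If every separated set $X$ of $G$ has $\chi(X)\le\omega(X)^d$, then $\chi(G)\le\omega(G)^{16d+43}$.
\end{lemma}

\begin{proof}
Let $D=16d+43$. The hypothesis passes to induced subgraphs, so we use induction on $w=\omega(G)$, and may assume that $w\ge2$.

Build a tree of sets with root $V(G)$. A set $Z$ is a \emph{module} if every vertex outside it is pure to it. If $Z$ is a module, pick $x\in Z$ and let the children of $Z$ be the non-empty sets among $\{x\}$, $Z\cap N(x)$ and $Z-N[x]$. Thus a singleton repeats forever. Otherwise the children are the classes of vertices with the same neighbours outside $Z$. In both cases every vertex outside $Z$ is pure to each child. Hence grandchildren of $Z$ lying in different children are pure to each other. We claim:
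\begin{equation}\label{step}
\text{if $W\subseteq Z$ meets each child of $Z$ in a stable set, then $\chi(W)\le3\omega(W)^d$.}
\end{equation}
This is clear for a module. Otherwise each edge of $W$ is distinguished by some $u\notin Z$, which must lie in a sibling of $Z$. By construction, some vertex pure to $Z$ distinguishes $u$ from the vertices of $Z$. So $W$ is separated, proving~\eqref{step}.

For a vertex $v$, let $X_0(v)$ be the first set on its branch with clique number at most $w/2$, and let $X_1(v),X_2(v),\dots$ be the subsequent sets. Put $k_i=\lfloor\log_2(w/\omega(X_i(v)))\rfloor\ge1$. Let $j$ be least with $k_{j+1}\le2k_j$, and call $(k_0,\dots,k_{j+1})$ the \emph{profile} of $v$. There are at most $4^k$ profiles with $k_j=k$, and each has sum at most $4k$. Fix one, consider only the vertices with this profile, and let $q_i=2^{k_i+1}\le4^{k_i}$.

Suppose that $i\le j$ and $W$ meets each $X_i(v)$ in a stable set. For a clique of $W$, the sets $X_{i+1}(v)$ are pairwise complete and have clique number more than $w/q_{i+1}$. So $\omega(W)\le q_{i+1}$.

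Colour each $X_j(v)$ properly with at most $(w/2^k)^D$ colours, by induction. For $i=j-1,\dots,0$ in turn, use~\eqref{step} to split each colour into at most $3q_{i+2}^d$ colours so that each $X_i(v)$ is properly coloured. Every colour class now has clique number at most $q=q_1$.

Let $P(v)$ be the parent of $X_0(v)$, and let $P'(v)$ be the parent of $P(v)$, or the root if there is none. Split each colour according to the parity of the depth of $P(v)$ and the two numbers $\lceil q\,\omega(P(v))/w\rceil$ and $\lceil q\,\omega(P'(v))/w\rceil$. Consider a monochromatic edge $vv'$. Let $Z$ be the last set containing both ends, and let $P(v)$ and $P(v')$ be $h$ and $h'$ levels below $Z$, where $h\le h'$. Note that $h'-h$ is even.

If $h\ge2$, then $P(v)$ is complete to $P(v')$, which is impossible as both have clique number more than $w/2$. So $Z$ is $P(v)$ or $P'(v)$, according as $h$ is 0 or 1. Let $Z'$ be $P(v')$ or $P'(v')$ respectively. If $h'\ge h+2$, then $Z'$ is complete to $X_1(v)$. Then $\omega(Z)>\omega(Z')+w/q$, contrary to the colouring. Hence $h=h'\le1$.

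One application of~\eqref{step}, to the vertices with a common $P(v)$, removes the edges with $h=0$. A second, to the vertices whose sets $P(v)$ have a common parent, removes those with $h=1$. Since $18q^{2d+2}\le q^{2d+5}$, we have used at most
\[(w/2^k)^D\prod_{i=1}^{j+1}q_i^{2d+5}\le w^D2^{-Dk}2^{8k(2d+5)}=w^D8^{-k}\]
colours on this profile. Summing over the profiles gives $\chi(G)\le w^D$.
\end{proof}

\section{Systems of covers}

We now set up the covers used in the rest of the paper. They are relatives of the multicovers in~\cite{csss,davies}.

Until the end of Section~8, let $\mathcal G$ be a pivot-minor-closed class, let $H\notin\mathcal G$, and suppose that there are graphs $G_n\in\mathcal G$ with $\chi(G_n)>\omega(G_n)^n$. To avoid tracking exponents, we fix a non-principal ultrafilter on $\mathbb N$ and suppress $n$. Thus graphs, sets and vertices depend on $n$, and each assertion is meant for almost all $n$. Numbers called \emph{fixed} or \emph{bounded} do not grow with $n$.

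Suppose that some set $X$ has $\chi(X)>\omega(X)^d$ for every fixed $d$, while $\chi(N(v)\cap X)\le\omega(X)^a$ for some fixed $a$ and all $v\in X$. Then we replace $G$ by $G[X]$, put $w(C)=\omega(G)$ for all sets $C$, and call this the \emph{sparse case}. Otherwise we put $w(C)=\omega(C)$ and call this the \emph{dense case}. A set $C$ is \emph{large} if $\chi(C)>w(C)^d$ for every fixed $d$. If a large set $C$ is the union of $w(C)^{O(1)}$ sets, then one of them is large.

In the dense case, every large set $C$ contains a vertex $h$ such that $C\cap N(h)$ is large. This set is covered by a maximum clique in it and the non-neighbourhoods of the vertices of that clique. Therefore
\begin{equation}\label{hz}
\text{every large set $C$ contains an edge $hz$ with $(C\cap N(h))-N[z]$ large.}
\end{equation}

A \emph{move} replaces a large set $C$ by a large subset $C'$. In the dense case only, it may also eliminate a nonsingular subset of $C-C'$ whose vertices are pure to $C'$. A move preserves the graph on $C'$, and a sequence of moves is a move. We continue to call the current graph $G$.

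A \emph{system} consists of disjoint sets $C,L_1,N_1,\dots,L_m,N_m$, with $m$ fixed, such that
\begin{itemize}
\item $C$ is large,
\item each $N_i$ dominates $C$ and distinguishes every edge of $C$, and
\item each $L_i$ is connected, dominates $N_i$, and is anti-complete to $C$ and to $L_{i'}\cup N_{i'}$ for all $i'>i$.
\end{itemize}
We call $N_i$ a \emph{row}, its vertices \emph{cells}, and $L_i$ its \emph{hub}. Rows with smaller index are \emph{outer}, and those with larger index are \emph{inner}. If $N_i$ distinguishes every edge of $C$, then the vertices it fails to dominate form a stable set, which we discard without comment. In particular moves preserve systems. To \emph{shrink} a system is to pass to subsets of $C$ and of the rows that still form a system.

\begin{lemma}\label{refine}
Given a colouring of the vertices with boundedly many colours, a system can be shrunk so that each of $C,N_1,\dots,N_m$ is monochromatic.
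\end{lemma}

\begin{proof}
This is clear for $C$. It remains to treat a partition of one row into two sets $N'$ and $N''$. Classify the vertices of $C$ by their neighbours in $N'$. If some class is large, then $N''$ distinguishes its edges. Otherwise all classes can be coloured from one set of $w(C)^{O(1)}$ colours. Some colour is used on a large set, and $N'$ distinguishes the edges of that set.
\end{proof}

\begin{lemma}\label{isolate}
Let $X$ be a bounded set of cells and vertices of $C$. By a move and shrinking, we can arrange that $X$ is disjoint from the system and anti-complete to $C$, and that each vertex of $X$ is pure to each row. This changes no adjacency within $X$, and none at a vertex that was anti-complete to $C$.
\end{lemma}

\begin{proof}
Shrink $C$ so that it avoids $X$ and each vertex of $X$ is pure to it. In the sparse case $X$ is now anti-complete to $C$. In the dense case, eliminate the edge given by~\eqref{hz} and pass to the large set given there, which has the same effect. The cells in $X$ now distinguish nothing, so we can remove them from their rows. Finally apply Lemma~\ref{refine}.
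\end{proof}

We refer to this as \emph{isolating} $X$. A system is \emph{starless} if, after any moves and shrinking, no vertex is both anti-complete to $C$ and complete to a row.

\begin{lemma}\label{system}
For every fixed $m$, moves and vertex deletions yield a system with $m$ rows that either is starless or has a single vertex in each hub.
\end{lemma}

\begin{proof}
We first show that a move on any large set produces, inside that set, a system with one row.

In the sparse case, take a breadth-first levelling of a component of largest chromatic number. Some level $C$ is large, and it is at distance at least two from the root. Let $N_1$ be the previous level and $L_1$ the union of the levels before that. Vertices of $C$ with the same neighbours in $N_1$ have a common neighbour, so they induce a graph of chromatic number $w(C)^{O(1)}$. Hence $N_1$ distinguishes the edges of a large subset of $C$.

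In the dense case, take a vertex $x$ with a large neighbourhood. By Lemma~\ref{separated}, the graph on this neighbourhood has a large separated set $X$. Let $N_1$ consist of the witnesses $u$, and let $L_1$ consist of $x$ and the witnesses $a$. Eliminate an edge $hz$ of $X$ as in~\eqref{hz}, and let $C=(X\cap N(h))-N[z]$. Now $L_1$ is anti-complete to $C$, and $x$ is still adjacent to every $a$. A witness $u$ that was pure to $\{h,z\}$ is still adjacent to $x$, and any other $u$ is now adjacent to its $a$. So we have a system.

If every large set yields in this way, by some move, a one-row system with a single-vertex hub, then we take $m$ of these, each inside the set $C$ of the previous one. Otherwise we delete everything outside a large set that yields none, and apply the construction above $m$ times. The result is starless.
\end{proof}

\section{Twisted grids}

In this section we exclude a pattern resembling the comparability grids of~\cite{gkmw}. We begin by finding a small obstruction to $C$ being a circle graph.

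Orient every pair of cells from different rows arbitrarily. A \emph{chain} is a sequence $u_1,\dots,u_k$ of cells from different rows with all arcs directed forwards. Its \emph{places} are the $k+1$ positions before, between and after its terms. A vertex $c\in C$ has an \emph{end} at each place where the sequence $0,A(c,u_1),\dots,A(c,u_k),0$ changes, where $A$ is the adjacency matrix.

\begin{lemma}\label{bad}
In a system with $200$ rows there is a cyclic triangle of cells, or else a chain together with one of the following in $C$:
\begin{enumerate}[label=(\alph*)]
\item a vertex with at least four ends;
\item two vertices with two ends each, at four different places, that are adjacent if and only if their ends do not alternate;
\item an induced path $c_1c_2c_3$ of vertices with two ends each, one at a common place, such that the other ends are at different places and occur in the order $c_1,c_2,c_3$ when read cyclically from the common place.
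\end{enumerate}
\end{lemma}

\begin{proof}
Suppose not. By Theorem~\ref{bondy}, each strong component meets at most two rows. List the components so that arcs between them go forwards, and group them greedily into consecutive \emph{segments} $S_1,S_2,\dots$, each meeting between 20 and 40 rows.

The neighbours of a vertex $c\in C$ meet every row. Let $\ell(c)$ be least such that its neighbours in segments up to $S_{\ell(c)}$ meet three rows, and define $r(c)$ symmetrically from the right. Apart from cells in at most four exceptional rows, $c$ has no neighbours outside $S_{\ell(c)},\dots,S_{r(c)}$. Hence $r(c)\ge\ell(c)+2$. As (a) fails, $c$ is complete to the segments strictly between these two. If $|\ell(c)-\ell(c')|\le1$ and $|r(c)-r(c')|\le1$, then at most $8+4\cdot40$ rows distinguish $c$ and $c'$, so they are non-adjacent.

Partition $C$ into three sets, in each of which some residue modulo 3 is avoided by both $\ell$ and $r$. Consider one such set, and call the runs of indices avoiding its residue \emph{zones}. Each vertex determines a pair of different zones, and adjacent vertices determine different pairs. Given at most three vertices, pick a cell from a segment between each two consecutive zones that they use. We can pick these cells from different rows, avoiding the at most 12 exceptional rows. The ends of the vertices on this chain then correspond exactly to their zones.

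As (b) fails, vertices with disjoint pairs are adjacent exactly when the pairs cross. As (c) fails, the vertices using any one zone induce a comparability graph. Let $\omega=\omega(C)$. The crossing pairs form a circle graph that is a subgraph of $G[C]$, so by Theorem~\ref{circle} it has a colouring with $7\omega^2$ colours. The pairs of one colour form an outerplanar graph on the zones. This is a union of two forests, and so of four star forests. The vertices belonging to one star forest induce a disjoint union of comparability graphs. Hence $\chi(C)\le84\omega^3$, a contradiction.
\end{proof}

Let $W$ be a cyclic word in which each letter occurs an even number of times. Let $I(W)$ be the graph in which two letters $u,v$ are adjacent if the number of pairs consisting of an occurrence of $u$ and a later occurrence of $v$ is odd. This does not depend on where we start reading. To \emph{switch} a letter that occurs twice means that, on arriving at either occurrence, we continue from just after the other. Switching several letters breaks $W$ into cycles. The next lemma is a form of the classical correspondence between pivots and Euler tours~\cite{kotzig,bouchet}.

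\begin{lemma}\label{switch}
Divide the letters of $W$ into \emph{helpers}, each occurring twice, and \emph{special} letters. Let $D$ be a graph on the special letters. Suppose that after switching all helpers, the special occurrences lie on one cycle and spell $W'$. Then $I(W')+D$ is a pivot-minor of $I(W)+D$.
\end{lemma}

\begin{proof}
If there are several cycles, then some helper is passed by two of them. Deleting this helper merges the two cycles and leaves $W'$ unchanged. So assume that there is one cycle. If any helpers remain, then two of them alternate, as otherwise some helper would cut off a cycle by itself. Write $W=uPvQuRvS$. Eliminating the edge $uv$ gives $I(RQPS)+D$, and $RQPS$ is also the result of switching $u$ and $v$. Now use induction.
\end{proof}

Consider a system with $M$ rows, numbered either in the usual order or in reverse. A \emph{twisted grid} consists of vertices $v_{ij}$, for $i,j\in[M]$, outside the system and anti-complete to $C$, such that $v_{ij}$ is complete to $N_{i'}\cup\{v_{i'j'}:j'>j\}$ if $i<i'$, and anti-complete to this set if $i>i'$.

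\begin{lemma}\label{twisted}
If $M$ is large enough in terms of $H$, then there is no twisted grid.
\end{lemma}

\begin{proof}
Suppose that there is one. Reserve the rows $3,6,9,\dots$ up to $M-2$. For cells $u,v$ with $u$ in the lower-numbered row, orient $u\to v$ if and only if they are adjacent. Apply Lemma~\ref{bad} to the first 200 reserved rows and isolate the resulting configuration, which has at most 203 vertices. Retain a $2^{-203}$ fraction of the subsequent reserved rows so that each of its vertices is pure to their union, and repeat. By the pigeonhole principle we obtain as many configurations as we wish that are isomorphic, including their orientations and their adjacencies to cells of later configurations. We represent these later cells by one extra cell $\infty$.

\medskip\noindent\emph{A word for one configuration.}
After discarding some vertices, we describe a configuration by a word containing each cell, including $\infty$, once. The order of the cells should give their orientation. A vertex of $C$ should be adjacent to a cell if and only if it occurs an odd number of times before it, and two vertices of $C$ should be adjacent if and only if they alternate. Either these rules will fail for exactly one \emph{special pair}, or they will all hold and there will be one special vertex with at least four occurrences. The other vertices are helpers.

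Suppose that there is a cyclic triangle $a\to b\to c\to a$. If possible choose it with $b=\infty$, and use the word $a\infty c$. Otherwise its three vertices are on the same side of $\infty$, and we use $abc\infty$ or $\infty abc$. The special pair is $a,c$.

Otherwise $\infty$ can be inserted into the chain, and one of (a)--(c) holds for the longer chain. The only case to check is when $\infty$ separates the three ends at the common place in (c). For alternation to agree with adjacency, these ends would need to have $c_1$ before $c_2$, $c_2$ before $c_3$, and $c_3$ before $c_1$. Some pair separated by $\infty$ violates this, and so satisfies (b). Now write the vertices of $C$ into the chain at their ends, using the order $c_1c_2c_3$ at the common place in (c). The special vertices are the vertex in (a), the pair in (b), or the pair $c_1,c_3$ in (c).

In all cases, each special occurrence is followed immediately by a helper cell, by $\infty$, by the end of the word, or by a helper whose other occurrence is followed by one of these three.

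\medskip\noindent\emph{A word for all configurations.}
Before, between and after the configurations that we use, we set aside three configurations as a \emph{spacer}. If the word has cells on both sides of $\infty$, we keep a cell on the left from the first of the three and a cell on the right from the second. Otherwise we keep one cell from each of the first and third. If in this case the side without cells is non-empty, then some vertex of $C$ is adjacent to $\infty$. We keep that vertex from the second configuration and write it once on each side of $\infty$. All vertices of spacers are helpers.

Form a word $Z$ by substituting each word for $\infty$ in the one before, and deleting the last $\infty$. Let $U$ list the cells of $Z$ in the order of their rows. The vertices we have kept induce $I(UZ)+D$, where $D$ is the matching of special pairs. Switch all helpers. Thanks to the spacers, a walk that starts at the beginning of $Z$, or just after a special occurrence in $Z$, jumps to a gap of $U$ before meeting a special occurrence. Here the two ends of $U$ count as gaps.

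So each special occurrence lies on its own \emph{stretch} of a cycle, running from the last gap of $U$ before it to the first gap of $U$ after it. No stretch passes directly from the end of $U$ to the beginning of $Z$. In each gap at most one stretch finishes and at most one starts, and we place the finish before the start.

\medskip\noindent\emph{Reordering.}
Take any cyclic order of the stretches. For each stretch, insert a new letter $x$ at its finish and a new letter $x'$ at the start of its successor. Write all the pairs $xx'$ one after another between $U$ and $Z$. The new letters can be realised by vertices $v_{ij}$ of the grid: choose unreserved rows $i$ according to their first occurrences, and indices $j$ according to their second occurrences. Switching them too joins the stretches in the chosen order. By Lemma~\ref{switch}, $\mathcal G$ contains $I(W')+D$ for every arrangement $W'$ of the special occurrences.

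The graph obtained from $H$ by subdividing every edge twice has $H$ as a pivot-minor, and is the sum of a star forest and a matching. Both of these are circle graphs. If we have special pairs, we let $D$ supply the matching, deleting unwanted partners, and let $W'$ supply the star forest. Otherwise we use two occurrences of each letter for the star forest, then two more for the matching, and write any others in consecutive pairs. Either way $H\in\mathcal G$, a contradiction.
\end{proof}

\section{Hinges}

Here we find the subgraph that will take us beyond line graphs. This section does not depend on Sections~3--5.

A \emph{hinge} is a graph whose vertices are partitioned into three cliques $K,K_1,K_2$ of size 7 and a nonsingular set $S$ of size at most 4, with two properties. Each vertex of $S$ is pure to each of the three cliques. After eliminating $S$, the clique $K$ is complete to $K_1\cup K_2$, and $K_1$ is anti-complete to $K_2$.

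\begin{lemma}\label{findhinge}
There is an integer $\tau$ such that every graph $G$ with no induced hinge can be partitioned into at most $(\omega(G)+1)^{30}$ sets with no clique of size $\tau$.
\end{lemma}

\begin{proof}
Let $\omega=\omega(G)$, let $t$ be a large constant, and let $\tau$ be much larger. By the bipartite Ramsey theorem, any four $\tau$-cliques have $t$-subsets that are pairwise disjoint and pure, and to each of which two given vertices are pure. For $\tau$-cliques, write $K\approx K'$ if no 14-subset of $K$ is anti-complete to a 14-subset of $K'$.

Suppose that $t$-sets $A\subseteq K$ and $A'\subseteq K'$ are complete to each other. We claim that $K\approx K'$. If not, take anti-complete 14-sets $B\subseteq K$ and $B'\subseteq K'$. Pass to disjoint 7-subsets of these four sets with $A$ pure to $B'$. Then $A\cup B\cup B'$ or $A'\cup A\cup B'$ is a hinge, a contradiction. Thus pure $t$-subsets of $K$ and $K'$ are complete exactly when $K\approx K'$. As there is no hinge, $\approx$ is an equivalence relation.

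No vertex $z$ is complete to three pairwise anti-complete $t$-cliques, since eliminating $z$ and a vertex of one of them would exhibit a hinge. So each vertex lies in cliques of at most two equivalence classes.

Join two classes if they share a vertex. We claim that this graph has maximum degree at most $\omega$. Let a class $P$ share $z_1$ with $P_1$ and $z_2$ with $P_2$, where the three classes are different. Then $z_1\ne z_2$, and it suffices to show that they are adjacent. For $i=1,2$, take cliques of $P$ and $P_i$ containing $z_i$, and pass to $t$-subsets $A_i$ and $B_i$ as in the first paragraph, with $z_1,z_2$ pure to all four. Then $A_1$ is complete to $A_2$, and the other pairs of these sets are anti-complete. By the previous paragraph, $z_i$ is anti-complete to $B_{3-i}$. Pick $b_i\in B_i$. If $z_1$ is anti-complete to $A_2$, then $S=\{z_1,b_1\}$ gives a hinge with cliques in $A_1,A_2,B_1$. So $z_1$ is complete to $A_2$. If now $z_1$ and $z_2$ are non-adjacent, then $S=\{z_1,b_1,z_2,b_2\}$ gives a hinge with cliques in $A_2,B_1,B_2$. This proves the claim, so we can colour the classes properly with $\omega+1$ colours.

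Next we treat one class $P$, following an argument of Wagon~\cite{wagon}. Let $Q$ be a largest clique containing a member of $P$. All $\tau$-subsets of $Q$ belong to $P$. Give each vertex $v$ a \emph{$P$-label}: a 14-subset of $Q-N(v)$ if there is one, and the set $Q-N(v)$ otherwise. Suppose that all vertices of some $K\in P$ have the same label $R$. If $|R|=14$, this contradicts the definition of $\approx$. Otherwise $K\cup(Q-R)$ is a clique larger than $Q$, again a contradiction.

Finally, colour $v$ by the set of pairs (colour of $P$, $P$-label of $v$) over the at most two classes $P$ in whose cliques it lies. There are at most $(\omega+1)^{15}$ possible pairs, and no $\tau$-clique is monochromatic.
\end{proof}

\begin{lemma}\label{usehinge}
Consider a graph on the disjoint union $X\cup R$, with loops allowed on $R$. Suppose that $X$ induces a hinge, and that adjacent vertices of $X$ have different neighbourhoods in $R$. Then after eliminating some nonsingular subset of $X$, the matrix on $R$ has a principal submatrix of order $2$ or $3$ that is nonsingular and not diagonal.
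\end{lemma}

\begin{proof}
Suppose not. An edge with an unlooped end, or an induced path on three looped vertices, would give such a submatrix. So after any elimination in $X$, the matrix on $R$ is an equivalence relation on its looped vertices and is zero elsewhere. The set of looped vertices never changes. Write $\phi(x)$ for the current neighbourhood of $x$ in $R$, viewed also as a vector. Call an edge $xy$ of $X$ \emph{active} if $\phi(x)$ and $\phi(y)$ are non-empty and different, and put $Q(xy)=\phi(x)\cup\phi(y)$. The following two claims hold after any elimination in $X$.

\medskip\noindent\emph{(1) If $e$ and $f$ are anti-complete active edges, then $Q(e)$ and $Q(f)$ are equal or disjoint.}

Eliminating $e$ toggles the edges of a connected complete multipartite graph on $Q(e)$. A class with an element outside $Q(e)$ remains a class, so none of its rows change and it misses $Q(e)$. Thus $Q(e)$ is a union of classes. Likewise $Q(f)$ is a union of classes both before and after eliminating $e$. So no toggled edge has exactly one end in $Q(f)$, and $Q(e)$ is contained in $Q(f)$ or disjoint from it. Symmetry gives (1).

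\medskip\noindent\emph{(2) If $A,B\subseteq X$ are anti-complete cliques of size at least $6$, and $\phi$ is injective on each, then $\phi(a)\cap\phi(b)=\emptyset$ for all $a\in A$ and $b\in B$.}

Suppose that this fails for $a$ and $b$. Discard from each clique its vertex with empty neighbourhood in $R$, if any. By (1), all edges of $A$ at $a$ and all edges of $B$ at $b$ have the same set $Q$. By (1) again, so do all edges of $A$. Hence the sets $\psi(x)=Q-\phi(x)$ for $x\in A$ are disjoint. Eliminate an edge $xy$ of $A$ with $\psi(x)\ne\emptyset$. For the remaining vertices $v\in A$, of which there are at least three, $\phi(v)$ becomes $Q-(\psi(v)\cup\psi(x)\cup\psi(y))$. So some active edge of $A$ now has a proper subset of $Q$ as its set, while $B$ is unchanged. This contradicts (1).

\medskip
Eliminate the set $S$ of the hinge. On each of its three cliques $\phi$ is shifted by a constant, and so remains injective. Take distinct $x,y\in K$ and a coordinate $r$ with $\phi_r(x)\ne\phi_r(y)$, and fix $a\in K_1$ and $b\in K_2$. Eliminating $xy$ flips both $\phi_r(a)$ and $\phi_r(b)$, and leaves $K_1$ anti-complete to $K_2$. Applying (2) with and without this elimination shows that $\phi_r(a)\ne\phi_r(b)$.

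Instead eliminate $va$, for any $v\in K$. Then $K-v$ becomes anti-complete to $K_2$, the value $\phi_r(b)$ becomes 1, and for $v'\in K-v$ the value $\phi_r(v')$ becomes $\phi_r(v')+\phi_r(v)+\phi_r(a)$. By (2), the original values satisfy $\phi_r(v)+\phi_r(v')=\phi_r(a)$ for all distinct $v,v'\in K$. This is impossible, since $x$ and $y$ differ at $r$ while some two vertices of $K$ agree there.
\end{proof}

\section{Networks}

We now use the hubs to connect small subgraphs of $C$. Let $\mathcal X$ be a fixed finite family of non-null graphs such that every large set contains an induced copy of one of them. Fix integers $M\ll m\ll t\ll s$, each large enough in terms of the previous ones, and take a system with $m$ rows from Lemma~\ref{system}.

First choose $s$ \emph{base columns} one after another, isolating each. Base column $j$ consists of a vertex $c_j\in C$ and a neighbour $v_{ij}$ of $c_j$ in each row $i$. For each remaining cell $u\in N_i$ and each $j$, fix a shortest path $P(u,j)=p_1\dots p_\ell$ in $L_i$ from a neighbour of $u$ to a neighbour of $v_{ij}$. Its \emph{vectors} are $o=p_1+p_3+\cdots$ and $e=p_2+p_4+\cdots$. The \emph{value} of a vector $x$ on a vertex $v$ is $A(x,v)$. By Lemma~\ref{refine}, we may assume that the parity of $\ell$, and the values of $o$ and $e$ on the cells of base columns, depend on $u$ only through its row.

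Next choose $t$ \emph{main columns} one after another. Main column $g$ contains a set $X_g\subseteq C$ inducing a labelled member of $\mathcal X$. The \emph{trace} of a cell is its neighbourhood in $X_g$, and the column also contains one cell from each row for each trace occurring in that row. After choosing the column we isolate it. We then shrink the system so that, for each of its cells $u$ and each $j$, both vectors of $P(u,j)$ have constant value on each row. The \emph{later cells} for a column are those of later columns and those left in the system.

For a path $P(u,j)$, let $Y_0$, $Y_1$ and $Y_2$ be the longest runs of an even number of consecutive vertices starting from $p_1$, $p_2$ and $p_3$ respectively. These sets are nonsingular, and may be empty. Apply Ramsey's theorem to the base columns, then the pigeonhole principle to the main columns, and then Ramsey's theorem to the rows. We keep $M$ of each, renumbered, so that the following hold for the cells $u$ of main columns.
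\begin{itemize}
\item The graph on base column $j$, the parity of $|P(u,j)|$, and the values of the vectors of $P(u,j)$ on cells of main columns do not depend on $j$. Their values on $v_{i'j'}$ depend on $j$ and $j'$ only through the sign of $j'-j$.
\item All main columns induce the same labelled graph. Corresponding vertices and vectors of different main columns have the same values on later cells of any given row.
\item All these data, and the change that eliminating $Y_0$, $Y_1$ or $Y_2$ makes to a pair of cells of the kept columns, depend on the at most three rows involved only through their relative order.
\end{itemize}
If the cells of some trace treated later cells of inner rows and of outer rows differently, they would form a twisted grid. So by Lemma~\ref{twisted}, each vertex $x$ of a main column has a single adjacency $f(x)\in\mathbb F_2$ to all later cells outside its own row.

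A \emph{link} is a path with at most two interior vertices, from a vertex called a \emph{node} to a vertex called a \emph{leg}. Its vertices may have loops, but if there are two interior vertices then the one next to the leg has none. A \emph{network} consists of pairwise non-adjacent nodes and pairwise anti-complete \emph{devices}. A device is specified by a main column $g$, a nonsingular set $S\subseteq X_g$, a sequence of traces, and a node for each term of the sequence. It consists of $S$, one leg for each term, adjacent to $S$ as the trace prescribes, and the interior of a link from each leg to its node. A link may instead be \emph{grounded}, meaning that its node is omitted. We require that
\begin{itemize}
\item all links are copies of one path with loops, independent of the specification,
\item every edge at a node or interior vertex either belongs to a link, or joins an interior vertex of the link of some leg to an earlier leg of the same device, and
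\item the graph on the legs and interior vertices of a device depends only on $g$ and the sequence of traces.
\end{itemize}

\begin{lemma}\label{network}
There is an absolute constant $\rho$ such that the following holds for each $q$, once $M$ is large enough. There are $q$ main columns such that every specification with at most $q$ nodes, at most $q$ legs, and at most one device on each of these columns is realised by a network. The network is obtained from an induced subgraph of $G$ by
\begin{itemize}
\item eliminations, and perturbations of total rank at most $\rho$,
\item changes of basis among the nodes, or among the interior vertices when links have two of them, and
\item finally adding looped nodes whose elimination restores the previous matrix.
\end{itemize}
If $\omega(G)<M$, then the network has no loops.
\end{lemma}

\begin{proof}
Each leg will be a cell of its main column with the given trace, in a row used for no other leg. Within a device, earlier legs are in rows further out. Vertices that we do not mention are deleted.

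To \emph{use} $Y_a$ for a path $P(u,j)$ in row $i$, we eliminate it together with the corresponding set for the cell of the same column and trace in row $i-1$. Nothing else is kept from row $i-1$. Hubs are pairwise anti-complete, so the changes add, and they cancel on every pair of cells in rows further out. Inner rows and the sets $X_g$ are unaffected. Computing lifts shows that the remaining effects we need are as follows, where values are taken on cells of outer rows.
\begin{itemize}
\item Using $Y_0$ adds the values of $e$ to the adjacencies of $u$. If $\ell$ is even, it also toggles $uv_{ij}$ and adds the values of $o$ to the adjacencies of $v_{ij}$.
\item Using $Y_1$ gives $p_1$ the values of $o$ and leaves it adjacent to $u$. If $\ell$ is odd, then $p_1$ is afterwards adjacent to $v_{ij}$, and the values of $e$ are added to the adjacencies of $v_{ij}$.
\item Using $Y_2$ gives $p_2$ the values of $e$.
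\end{itemize}
In particular either vector, if non-zero, can be turned into an unlooped vertex.

\medskip\noindent\emph{Case 1: the hubs are single vertices, or some vector of the first main column has value $1$ on later cells of outer rows.}

For each row containing a leg we can obtain a vertex $x_i$ that, among the cells later than the first main column, is adjacent to those of row $i$, to none in inner rows, and uniformly to all or none in outer rows. It is either the hub itself or a vertex made as above in row $i+2$. The vertices $x_i$ are unlooped, pairwise non-adjacent, and anti-complete to every $X_g$.

Discard the base columns and the first main column, and let the next $q+1$ main columns serve as base columns. For this, take $c_j$ to be a fixed vertex of the member of $\mathcal X$, and $v_{ij}$ to be its neighbour with a fixed trace. Keep $v_{ij}$ when the leg in row $i$ is to be linked to node $j$. Put the devices in later columns, with two spare columns after each. Cells taken from spare columns are placed in different rows, outside all the rows containing legs.

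Add $f(v_{ij})$ to all entries among the kept base cells, diagonal included, and to all entries between them and the other cells. Add $f(c_j)$ to all entries between the vertices $c_j$ and these other cells. This is a perturbation of bounded rank. If $v_{ij}$ is now adjacent to the leg in its row, which does not depend on $i$ or $j$, then we do not keep $x_i$. Otherwise we keep it as their common neighbour. If the kept vertices $x_i$ are adjacent to outer rows, we replace each by its sum with the next one further out, and remove the edges between the outermost one and the spare cells by a perturbation. Each $x_i$ then has just its two intended neighbours.

It remains to separate the devices. A vertex $x$ of one device is adjacent to the legs of later devices if $f(x)=1$, and has no other neighbours in them. Suppose that the two spare columns contain, in order, a vertex $h$ with $f(h)=1$ and a cell $z$, where either $h$ is not a cell or $f(z)=0$. Then $hz$ is an edge. Eliminating it removes all edges from the preceding device to later cells, and changes nothing else. We do this after each device in turn. If there are no such $h$ and $z$, then $f$ is zero on $X_g$ and constant on cells. We then add this constant to all entries among the legs. The nodes are constructed below.

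\medskip\noindent\emph{Case 2: otherwise.}

The system is starless, so the columns are pairwise anti-complete. We place no device on the first main column, and put devices of later columns in rows further out. The vectors of a leg then vanish on the legs of all other devices. On base cells $v_{i'j'}$ of outer rows, each vector of $P(u,j)$ has a \emph{pattern} of three values, for $j'<j$, $j'=j$ and $j'>j$. The two patterns and the parity of $\ell$ are the same for all $u$ and $j$.

Suppose first that a pattern is not constant. We take the nodes from the base cells of row 1. If the pattern of $e$ is not constant, use $Y_0$ for each leg, giving links with no interior. Otherwise use $Y_1$ and keep $p_1$ as the interior. By a perturbation between the nodes and the vertices next to them in the links, we may assume that the pattern is $010$, $011$ or $001$. For a link to node $j$, use $P(u,j)$ in the first two cases and $P(u,j-1)$ in the third. A triangular change of basis among the nodes attaches each link to its own node only. Apart from grounding, this is the required network.

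Now suppose that both patterns are constant. Join a leg $u$ in row $i$ to $v_{ij}$ by using $Y_0$ if $\ell$ is even, and by using $Y_1$ and keeping $p_1$ if $\ell$ is odd. If a pattern is $111$, then some of these vertices have their adjacencies to all outer base cells toggled. To undo this, turn a vector of the first main column with pattern $111$ into a vertex $h$, in a row just outside those used for this leg. Just outside that, keep a cell $z$ of an otherwise unused base column. The neighbours of $h$ are the base cells further out, and the other neighbours of $z$ are the affected vertices. So eliminating these edges $hz$, from the innermost outwards, restores the adjacencies.

\medskip\noindent\emph{Nodes and grounding.}

In Case 1 and in the last paragraph, each leg is now joined to a base cell, directly or through one unlooped vertex. Base cells of different columns are non-adjacent. Those within a column are uniformly non-adjacent or uniformly adjacent.

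If they are non-adjacent, we take the vertices $c_j$ as nodes. In Case 1, $c_j$ may also be adjacent to the cells of all later base columns, and a triangular change of basis corrects this. If they are adjacent, we instead add for each base column a looped node adjacent to its kept cells, and toggle all edges and loops on these cells. Eliminating the new node would restore the previous matrix.

To ground links, attach them all to one extra node. Make this node isolated and looped by a perturbation of rank 2, and eliminate it. If it would have been an added node, we just toggle the edges and loops on its cells, which has rank 1.

Finally, suppose that $\omega(G)<M$. Then $f$ is zero on cells, and the cells $v_{ij}$ of a base column are pairwise non-adjacent in $G$, since otherwise we would have a clique of size $M$. So none of the steps leaves a loop.
\end{proof}

\section{Polynomial $\chi$-boundedness}

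We are ready to prove Theorem~\ref{main}. A \emph{toggle} is a device with two designated links, together with boundedly many private nodes and one-leg devices, whose elimination adds to the two designated nodes a $2\times2$ matrix with off-diagonal entry 1. This matrix must not depend on which nodes are chosen.

Call the links \emph{indirect} if their interior is a single unlooped vertex, and \emph{direct} otherwise. The interior of a direct link is nonsingular, and we always eliminate it first. This adds a constant $\delta$ to the loop of its node, and makes the node adjacent to its leg and possibly to earlier legs of the same device. The last leg of a device is affected only by its own link, so its diagonal entry becomes a constant $\lambda$.

The \emph{port} of a link is its node if it is direct, and its interior vertex if it is indirect. The adjacency matrix between the ports and the legs of a device is unitriangular. So we can change basis among the legs, fixing the last one, so that each port is adjacent to its own leg only. Let $B(S)$ be the matrix on the legs in this basis after eliminating $S$. The change of basis does not depend on $S$. Eliminating the rest of the device adds the following matrix to its nodes:
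\begin{equation}\label{effect}
B(S)\ \text{ for indirect links,}\qquad B(S)^{-1}\ \text{ for direct links.}
\end{equation}
In the second case $B(S)$ has to be nonsingular. Rows and columns of grounded links are omitted.

\begin{lemma}\label{toggle}
Suppose that $\mathcal X$ is the family of hinges, or that $\mathcal X=\{K_2\}$ and the networks have no loops. Then every main column given by Lemma~\ref{network} supports a toggle.
\end{lemma}

\begin{proof}
Let $cc'$ be an edge of $X_g$. Each row dominates and distinguishes $c$ and $c'$, so there are two traces whose restrictions to $\{c,c'\}$ are linearly independent. For a device with these two legs, $B(\emptyset)$ and $B(\{c,c'\})$ differ by the non-zero alternating $2\times2$ matrix. So one of them has off-diagonal entry 1. By~\eqref{effect} this gives a toggle if the links are indirect. It also does so if they are direct and $\lambda=0$, because the matrix is then nonsingular.

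So assume that the links are direct and $\lambda=1$. Then there are loops, so $X_g$ is a hinge. A one-leg device with $S=\emptyset$ adds $\delta$ to the loop of its node if we delete its leg, and $\delta+1$ if we eliminate its leg. Thus we can set the loop of any node as we wish.

Take a device with one leg of every trace. Adjacent vertices of $X_g$ have different neighbourhoods among the legs, and this survives the change of basis. By Lemma~\ref{usehinge}, some $B(S)$ has a nonsingular principal submatrix $B'$ of order 2 or 3 that is not diagonal. Link every leg outside $B'$ to a private node, and arrange that this node has no loop. Eliminating such a leg with its node simply deletes both. The inverse of $B'$ has a non-zero off-diagonal entry. Designate the two corresponding links, and ground the third if there is one.
\end{proof}

\begin{lemma}\label{finish}
If $q$ is large enough, then some main column given by Lemma~\ref{network} supports no toggle.
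\end{lemma}

\begin{proof}
Suppose otherwise, and let $F$ be given by Lemma~\ref{count} for $\mathcal G$ and $2\rho$. Take a node for each vertex of $F$ and a toggle for each edge. Attach a pendant \emph{terminal} to each of these nodes by means of a one-leg device with $S=\emptyset$. For direct links the terminal is the leg. For indirect links it is the interior vertex, and we delete the leg. After eliminating everything but these nodes and the terminals, the matrix $\Gamma$ on the nodes is $F$ with some loops.

Choose $J$ with $\Gamma[J]$ nonsingular and $|J|=\operatorname{rank}\Gamma$. Build the network again without the nodes of $F$ outside $J$ and their terminals, grounding the links that led to them. The matrix on the nodes is now $\Gamma[J]$. Eliminating them leaves $\Gamma[J]^{-1}$ plus a diagonal matrix on the terminals.

Every change of basis took place among vertices that were later eliminated, and the added nodes could have been eliminated first. Each perturbation could have been made at the start, as it involves no vertex eliminated before it. So our final matrix is a Schur complement of a perturbation of rank $\rho$ of an induced subgraph of $G$. By Lemma~\ref{perturb} it is within rank $2\rho$ of a graph in $\mathcal G$. This contradicts the choice of $F$.
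\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first show that $\mathcal G$ is $\chi$-bounded. If not, let $\omega$ be least such that its graphs with clique number $\omega$ have unbounded chromatic number, and choose the graphs $G_n$ among these. Their neighbourhoods have bounded chromatic number, so we are in the sparse case. Hence nothing is eliminated while the system and its columns are chosen, and the clique number stays at most $\omega$. Take $\mathcal X=\{K_2\}$ and $M>\omega$. The networks have no loops, so Lemmas~\ref{toggle} and~\ref{finish} contradict each other.

Now suppose that no exponent $d$ works, and choose any graphs $G_n\in\mathcal G$ with $\chi(G_n)>\omega(G_n)^n$. The graphs of $\mathcal G$ with no $\tau$-clique have bounded chromatic number. So by Lemma~\ref{findhinge}, every large set contains an induced hinge. Taking $\mathcal X$ to be the family of hinges, we again obtain a contradiction from Lemmas~\ref{toggle} and~\ref{finish}.
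\end{proof}

\section{Linear 2-control}

For vertex-minors a single vertex can do the work of a hinge. The rows then need only dominate $C$, and so each step loses just a constant factor in the chromatic number.

\begin{proof}[Proof of Theorem~\ref{control}]
Suppose that there are graphs $G_n\in\mathcal G$ with $\chi(G_n)>n\chi^{(2)}(G_n)$. Now call $C$ large if $\chi(C)>d\chi^{(2)}(G)$ for every fixed $d$. We drop the requirement that rows distinguish edges, and allow no eliminations in moves.

Repeated breadth-first levelling gives a system with any fixed number of rows. Lemma~\ref{refine} holds, because when a row is split into boundedly many parts, one part dominates a large subset of $C$. No vertex is complete to $C$ or to a row, since $C$ would then lie in a ball of radius 2. So Lemma~\ref{isolate} holds and the system is starless. Choose columns as in Section~7 with $\mathcal X=\{K_1\}$. They are pairwise anti-complete, so $f=0$ and Lemma~\ref{twisted} is not needed. Nothing else about large sets was used in Section~7, so Lemma~\ref{network} holds.

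If we add any loops to $G$, eliminate a nonsingular set and then forget the loops, we obtain a vertex-minor of $G$. Indeed, we can eliminate one looped vertex or one edge with unlooped ends at a time. Lemmas~\ref{perturb} and~\ref{count} allow loops. Hence the proof of Lemma~\ref{finish} remains valid if we may change the loops on the legs and on the sets $X_g$ before building toggles.

Let $X_g=\{c\}$, give $c$ a loop, and take a device with two legs, both adjacent to $c$. Eliminate the interiors of the links if they are direct. By either deleting or eliminating $c$, we can make the two legs adjacent. By choosing their initial loops, we can also make both unlooped. Their matrix is then $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in every basis, so~\eqref{effect} shows that we have a toggle. This contradicts Lemma~\ref{finish}.
\end{proof}

\end{document}
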